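\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\bJ}{\mathbf J}
\newcommand{\1}{\mathbf 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\title{Phase transition of the planar $O(N)$ model for real $N$ between $1$ and $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random walk loop soup of intensity $N/2$, conditioned on its occupation field, defines the spin $O(N)$ model for every real $N>0$. For $N=\beta+1$ it plays the role of the angular part of Lupu's $\beta$-Dyson field with two eigenvalues. We show that on the square lattice this model, as well as its $\vert\phi\vert^{4}$ version, has a phase transition for every $N\in[1,2]$. At low temperature there are macroscopic loops, the susceptibility is infinite and the pressure is singular at zero field. Together with the exponential decay proved by Ding, Huang and Yang for real $N>2$, this places the threshold exactly at $N=2$, that is to say at $\beta=1$.
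\end{abstract}

\maketitle

\section{Introduction}

Since Symanzik \cite{Symanzik} and Brydges, Fröhlich and Spencer \cite{BFS}, it is known that a spin system with $O(N)$ symmetry can be written as a gas of random walk loops interacting through their local times. The number of components enters only as a weight per loop, so it can be any positive real number. In the language of Le Jan \cite{LeJan}, one takes a Poisson point process of loops, or \textit{loop soup}, of intensity $\alpha=N/2$. Conditioning it on its occupation field gives the spin $O(N)$ model, and weighting it by a quartic potential gives the $\vert\phi\vert^{4}$ model.

Intensities that are not half-integers also appear in the work of Lupu \cite{LupuDyson} on $\beta$-Dyson's Brownian motion. On any electrical network he constructs a field of two ``eigenvalues'' $\lambda_{1}\geq\lambda_{2}$, such that $(\lambda_{1}-\lambda_{2})^{2}/4$ is the occupation field of a loop soup with
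\begin{displaymath}
2\alpha=N=\beta+1.
\end{displaymath}
He points out that what distinguishes networks with cycles from trees is the angular part of the matrices. For $\beta\in\{1,2,4\}$ this angular part, given the eigenvalues, is a spin $O(\beta+1)$ model. For other $\beta$, its place is taken by the loops conditioned on their occupation field. Here we study how this object behaves at large scales in dimension two.

The prediction from physics is that the planar $O(N)$ model has a phase transition if and only if $N\leq 2$ \cite{Polyakov,CardyHamber,Nienhuis,JRS}. One direction was settled recently. Exponential decay of correlations at all temperatures is proved for integers $N\geq 3$ in \cite{OpenAI}, and for every real $N>2$, by means of loop soups, by Ding, Huang and Yang \cite{DHY}. In the other direction, to our knowledge only two values were known. These are $N=1$, the Ising model, and $N=2$, the XY model, treated by Fröhlich and Spencer \cite{FS} and again in \cite{EL,AHPS}. The proofs rely on structures specific to these values, such as contours, height functions and Ginibre's inequality.

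We prove that there is a phase transition for every real $N\in[1,2]$. More precisely, there is an absolute constant $J_{0}$ such that at any inverse temperature $J\geq J_{0}$, the model on a torus of any size has a non-contractible loop with probability at least $1/4$, and its spin field $\sigma$ satisfies
\begin{displaymath}
\sum_{\vert x\vert_{\infty}=r}\E[\sigma_{0}\sigma_{x}]\geq\dfrac{1}{32J(r+1)}.
\end{displaymath}
Moreover, the pressure is not twice differentiable at zero external field. The same holds for the $\vert\phi\vert^{4}$ model with any quartic coupling (Theorem \ref{Thm main}). In infinite volume, there is an infinite path or there are infinitely many loops around each face (Theorem \ref{Thm plane}). So the threshold $N=2$ in \cite{DHY} is sharp. It corresponds to $\beta=1$, which is also the threshold for collisions in $\beta$-Dyson's Brownian motion. We do not treat $N<1$, and we do not obtain the logarithmic decay of correlations predicted in \cite{JRS}.

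The proof splits the loops into a red family of weight $1$, which is an Ising model in a random environment, and a blue family of weight $N-1$. For $N\leq 2$, the set where red holds at least half of the local time dominates its complement, and so it has long crossings. An argument of this kind was given by Patrascioiu and Seiler \cite{PS} and by Aizenman \cite{Aizenman} for the XY model with a hard constraint that forbids vortices. Coloring of loops and planar self-duality are also at the heart of the work of Glazman, Harel and Zelesko \cite{GHZ}, who obtain large loops for $n\in[1,2]$ in the loop $O(n)$ model on the hexagonal lattice. In that model the loops are simple and disjoint. Ours cross each other, and nothing forbids vortices, so the crossings are cut by a positive density of defects. Our main step is to show that these defects are compensated by the fluctuations of the local time. The compensation restores the symmetry between a set and its complement exactly, so that no multiscale analysis is needed. For other results on these loop gases, including macroscopic loops in dimension $d\geq 3$, see \cite{BU,QT,FQQT}.

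The plan is the following. Section \ref{Sec soup} recalls the law of a loop soup given its occupation field. Section \ref{Sec color} deals with colorings and with the embedded Ising model. Section \ref{Sec main} contains the main theorem and its proof. In Section \ref{Sec plane} we pass to infinite volume and list some open questions.

\section{Loop soups conditioned on their occupation field}
\label{Sec soup}

Let $\G=(V,E)$ be a finite simple graph. A \textit{wiring} $w=(n,\pi)$ consists of the following data; compare with \cite{BU,QT}. Each edge $e$ carries $n_{e}\geq 0$ numbered \textit{links}, in such a way that the number of link ends at each vertex $x$ is an even number $2k_{x}$. At each vertex, $\pi$ gives a perfect matching of these ends. The matchings join the links into unrooted unoriented loops, and $\vert w\vert$ will denote the number of loops.

For $N>0$ and non-negative couplings $\bJ=(J_{e})_{e\in E}$, set
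\begin{equation}
\label{Eq weight}
W_{N,\bJ}(w):=N^{\vert w\vert}\prod_{e\in E}\dfrac{J_{e}^{n_{e}}}{n_{e}!}\prod_{x\in V}\dfrac{1}{[N]_{k_{x}}},
\qquad
[N]_{k}:=N(N+2)\cdots(N+2k-2).
\end{equation}
Let $Z_{N}(\bJ)$ be the sum of these weights and let $\PP_{N,\bJ}:=W_{N,\bJ}/Z_{N}(\bJ)$. If $N$ is an integer, Wick's formula on the unit sphere of $\R^{N}$ gives
\begin{displaymath}
Z_{N}(\bJ)=\int\exp\Big(\sum_{\{x,y\}\in E}J_{xy}\,s_{x}\cdot s_{y}\Big)\prod_{x\in V}ds_{x},
\end{displaymath}
where $ds_{x}$ is the uniform probability measure. In general $Z_{N}(\bJ)$ is finite, because $W_{N,\bJ}\leq W_{N',(N'/N)\bJ}$ for $N'=\lceil N\rceil$.

Now endow $\G$ with conductances $C(x,y)$ and a positive killing measure $K$, and set $c_{x}:=K(x)+\sum_{y\sim x}C(x,y)$. Let $\calL^{\alpha}$ be the continuous time random walk loop soup of intensity $\alpha$, and $L(\calL^{\alpha})$ its occupation field, normalized as in \cite{LeJan} and \cite[Section~5.2]{LupuDyson}. The next statement is a form of the representation in \cite{BFS}. We include the short computation.

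\begin{prop}
\label{Prop BFS}
Let $\alpha=N/2$. For $\ell\in(0,+\infty)^{V}$, set $J_{xy}=2C(x,y)\sqrt{\ell_{x}\ell_{y}}$. The density of $L(\calL^{\alpha})$ at $\ell$ is proportional to
\begin{displaymath}
Z_{N}(\bJ)\prod_{x\in V}\ell_{x}^{\alpha-1}e^{-c_{x}\ell_{x}}.
\end{displaymath}
Given $L(\calL^{\alpha})=\ell$, the discrete skeletons of the loops that make at least one jump, with roots and orientations forgotten, are distributed as the loops under $\PP_{N,\bJ}$.
\end{prop}

\begin{proof}
The skeletons form a Poisson point process in which a loop $\gamma$ has intensity $Nt(\gamma)/a(\gamma)$. Here $t(\gamma)$ is the product of $C(x,y)/\sqrt{c_{x}c_{y}}$ over the jumps, and $a(\gamma)$ is the number of cyclic shifts and reversals that preserve $\gamma$. A family of loops with multiplicities $m_{\gamma}$ is produced by $\prod_{e}n_{e}!/\prod_{\gamma}(m_{\gamma}!\,a(\gamma)^{m_{\gamma}})$ wirings. So the skeletons are the loops of a random wiring with law proportional to
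\begin{displaymath}
N^{\vert w\vert}\prod_{e\in E}\dfrac{C(e)^{n_{e}}}{n_{e}!}\prod_{x\in V}c_{x}^{-k_{x}}.
\end{displaymath}
Given the skeletons, the local times are independent Gamma variables of shape $\alpha+k_{x}$ and rate $c_{x}$. We multiply by their densities, and use $2^{k}\Gamma(\alpha+k)=[N]_{k}\Gamma(\alpha)$ and $\sum_{x}k_{x}=\sum_{e}n_{e}$.
\end{proof}

For an integer $N$, the mean of $n_{e}$ is $J_{e}$ times a spin correlation, so it is at most $J_{e}$. We will need a substitute for loop weights smaller than $1$, which stays uniform as the weight tends to $0$.

\begin{lemma}
\label{Lem links}
Let $0<M\leq 1$. For every $\bJ$ and every edge $e$, the mean of $n_{e}$ under $\PP_{M,\bJ}$ is at most $2+3J_{e}$.
\end{lemma}

\begin{proof}
Write $e=\{x,y\}$ and $A(n):=\sum_{\pi}M^{\vert(n,\pi)\vert}/\prod_{z}[M]_{k_{z}}$. Fix $n$ with $n_{e}\geq 1$, and let $n'$ be obtained by adding two links on $e$. We claim that $A(n')\leq 5A(n)$.

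Each matching $\pi'$ for $n'$ arises exactly once as follows. Take a matching $\pi$ for $n$. At $x$, either match the two new ends together, or choose one of the $2k_{x}$ old ends $a$, match it with the first new link, and match its former partner with the second one. Do the same at $y$, where the chosen old end, if any, is called $b$. The number of loops decreases only if $a$ and $b$ are both chosen and lie on different loops of $\pi$, and then it decreases by one.

Draw $\pi$ with probability proportional to $M^{\vert(n,\pi)\vert}$. Two given ends at the same vertex lie on different loops with probability at most $M$. Indeed, exchanging their partners is an injective operation which merges the two loops, and so divides the weight by $M$. By comparing $a$ and $b$ with the two ends of an old link on $e$, we see that $a$ and $b$ lie on different loops with probability at most $2M$. Since $M\leq 1$ and $k_{x},k_{y}\geq 1$,
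\begin{displaymath}
\dfrac{A(n')}{A(n)}\leq
\dfrac{(2k_{x}+1)(2k_{y}+1)+4k_{x}k_{y}\cdot 2M\cdot M^{-1}}{(M+2k_{x})(M+2k_{y})}\leq\dfrac{17}{4},
\end{displaymath}
which proves the claim.

The law of $n$ is proportional to $A(n)\prod_{e'}J_{e'}^{n_{e'}}/n_{e'}!$. Hence
\begin{displaymath}
\E\big[(n_{e}-2)_{+}^{2}\big]\leq\E\big[n_{e}(n_{e}-1)\1_{n_{e}\geq 3}\big]\leq 5J_{e}^{2},
\end{displaymath}
and the lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{Colorings and the embedded Ising model}
\label{Sec color}

A loop soup is a superposition of independent soups of smaller intensities. After conditioning on the total occupation field, this takes the following form. Let $N=N_{1}+\dots+N_{m}$, and let $w$ have law $\PP_{N,\bJ}$. Give the loops independent colors, the color $i$ having probability $N_{i}/N$. Let $w^{i}$ be the wiring formed by the links of color $i$, renumbered in increasing order, and $2k^{i}_{x}$ its number of ends at $x$. Given the colors, sample independently at each vertex a Dirichlet vector $(\xi^{1}_{x},\dots,\xi^{m}_{x})$ with parameters $(N_{i}/2+k^{i}_{x})_{1\leq i\leq m}$. One should think of $\xi^{i}_{x}$ as the share of the color $i$ in the local time at $x$. A color with $N_{i}=0$ is omitted, with the conventions $\xi^{i}=0$ and $Z_{0}=1$.

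\begin{lemma}
\label{Lem color}
Let $D$ be the Dirichlet distribution with parameters $(N_{i}/2)_{1\leq i\leq m}$. The joint law of the shares and of $(w^{1},\dots,w^{m})$ is
\begin{displaymath}
\dfrac{1}{Z_{N}(\bJ)}\prod_{i=1}^{m}W_{N_{i},\bJ^{i}}(w^{i})\prod_{x\in V}D(d\xi^{1}_{x},\dots,d\xi^{m}_{x}),
\qquad
J^{i}_{xy}:=J_{xy}\sqrt{\xi^{i}_{x}\xi^{i}_{y}}.
\end{displaymath}
Given these variables, the colors are interleaved uniformly and independently on each edge.
\end{lemma}

\begin{proof}
The weight of a colored wiring is \eqref{Eq weight} with $N^{\vert w\vert}$ replaced by $\prod_{i}N_{i}^{\vert w^{i}\vert}$. Each $(w^{1},\dots,w^{m})$ comes from $\prod_{e}(n_{e}!/\prod_{i}n^{i}_{e}!)$ colored wirings, all of the same weight. The Dirichlet distribution used at $x$ has density $[N]_{k_{x}}\prod_{i}(\xi^{i}_{x})^{k^{i}_{x}}/[N_{i}]_{k^{i}_{x}}$ with respect to $D$. The product of these three factors is the announced expression.
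\end{proof}

From now on $N\in[1,2]$. We use a \textit{red} color of weight $1$ and a \textit{blue} color of weight $N-1$. The red share at $x$ will be denoted $\xi_{x}$, and
\begin{displaymath}
H:=\{x\in V\,\vert\,\xi_{x}\geq 1/2\}.
\end{displaymath}
The next lemma is the reason for the threshold $N=2$.

\begin{lemma}
\label{Lem majority}
Given $w$, the set $H$ stochastically dominates $V\setminus H$.
\end{lemma}

\begin{proof}
Use three colors, with weights $N-1$, $2-N$ and $N-1$. By the aggregation property of Dirichlet distributions, each of the fields $\xi^{1}+\xi^{2}$ and $\xi^{2}+\xi^{3}$ has, given $w$, the law of $\xi$. Their sum is at least $1$. So wherever the first is smaller than $1/2$, the second is larger than $1/2$.
\end{proof}

Let $\kappa_{xy}:=J_{xy}\sqrt{\xi_{x}\xi_{y}}$ be the red couplings. We define a set $\omega$ of \textit{open} edges. An edge that carries a red link is open, and any other edge $e$ is opened independently with probability $1-e^{-\kappa_{e}}$. Let $\eta\subseteq\omega$ be the set of edges that carry an odd number of red links. It is an \textit{even} subgraph, meaning that all its degrees are even. What follows is the coupling of Lupu and Werner \cite{LW}, combined with that of Grimmett and Janson \cite{GJ}.

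\begin{lemma}[\cite{LW,GJ}]
\label{Lem FK}
Given $\xi$ and the blue wiring, the following holds.
\begin{enumerate}
\item $\omega$ is an FK-Ising configuration with couplings $\kappa$. It dominates the independent percolation with parameters $\tanh\kappa_{e}$, and is dominated by the one with parameters $1-e^{-2\kappa_{e}}$.
\item Given $\omega$, the set $\eta$ is a uniform even subgraph of $\omega$.
\item Given $(\omega,\eta)$, the numbers of red links are independent, and the law of the number on $e$ depends on $(\omega,\eta)$ only through the state of $e$. Given these numbers, the red matchings are uniform and independent.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{Lem color}, the red wiring has law $\PP_{1,\kappa}$. Since $[1]_{k}$ is the number of matchings of $2k$ ends, the matchings are uniform, and the red link numbers have law proportional to $\prod_{e}\kappa_{e}^{n_{e}}/n_{e}!$ under the constraint that $\eta$ is even. This gives (3). In the law of $(\omega,\eta)$, an edge of $\eta$ has weight $\sinh\kappa_{e}$, an edge of $\omega\setminus\eta$ has weight $\cosh\kappa_{e}-e^{-\kappa_{e}}=\sinh\kappa_{e}$, and a closed edge has weight $e^{-\kappa_{e}}$. This gives (2). Opening an edge multiplies the number of even subgraphs by $2$ if its endpoints are already connected, and by $1$ otherwise. So given the other edges, $e$ is open with probability $1-e^{-2\kappa_{e}}$, resp. $\tanh\kappa_{e}$. This gives (1).
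\end{proof}

\section{The phase transition on the square lattice}
\label{Sec main}

\subsection{The two models and the main theorem}

Let $\G$ be the torus $\T_{L}=(\Z/L\Z)^{2}$, $L\geq 5$, with unit conductances. Let $J>0$. For $f:V\to\R_{+}$, we denote by $J[f]$ the couplings $(Jf_{x}f_{y})_{\{x,y\}\in E}$. We write the occupation field as $\ell_{x}=J\rho_{x}^{2}/2$, so that given $\rho$, the wiring has law $\PP_{N,J[\rho]}$. We consider two choices for $\rho$.

\begin{itemize}
\item \textit{The conditioned soup.} The field $\rho$ is deterministic, with arbitrary values in $[1/2,2]$. The case $\rho\equiv 1$ is the \textit{spin $O(N)$ model} at inverse temperature $J$.
\item \textit{The $\vert\phi\vert^{4}$ model} with coupling $g>0$. The field $\rho$ has density proportional to
\begin{equation}
\label{Eq phi4}
Z_{N}(J[\rho])\prod_{x\in V}\rho_{x}^{N-1}e^{-gJ^{2}(\rho_{x}^{2}-1)^{2}}.
\end{equation}
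\end{itemize}
By Proposition \ref{Prop BFS}, the second model is the loop soup weighted by $\prod_{x}e^{c_{x}\ell_{x}-g(2\ell_{x}-J)^{2}}$. For an integer $N$ it represents the $\R^{N}$-valued field with density proportional to
\begin{displaymath}
\exp\Big(\sum_{\{x,y\}\in E}\phi_{x}\cdot\phi_{y}-g\sum_{x\in V}(\vert\phi_{x}\vert^{2}-J)^{2}\Big).
\end{displaymath}
The spin $O(N)$ model and the $\vert\phi\vert^{4}$ model will be called the \textit{homogeneous} models.

Given $\rho$, we color the loops and define $\xi$, $H$, $\omega$ and $\eta$ as in Section \ref{Sec color}. Set
\begin{displaymath}
u_{x}:=\rho_{x}\sqrt{\xi_{x}},\qquad v_{x}:=\rho_{x}\sqrt{1-\xi_{x}}.
\end{displaymath}
The red and blue couplings are then $J[u]$ and $J[v]$. As in the isomorphism of \cite{LupuClusters}, we give the clusters of $\omega$ independent uniform signs, and define the \textit{spin} $\sigma_{x}$ as $u_{x}$ times the sign of the cluster of $x$. For an integer $N$, this is the first coordinate of $\rho_{x}s_{x}$, resp. of $\phi_{x}/\sqrt{J}$. We have
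\begin{equation}
\label{Eq two point}
\E[\sigma_{x}\sigma_{y}]=\E\big[u_{x}u_{y}\1_{x\text{ and }y\text{ are connected in }\omega}\big].
\end{equation}
The pressure in an external field $h$, normalized to vanish at $h=0$, is
\begin{displaymath}
p_{L}(h):=\dfrac{1}{L^{2}}\log\E\Big[\exp\Big(h\sum_{x\in V}\sigma_{x}\Big)\Big].
\end{displaymath}

\begin{thm}
\label{Thm main}
There is an absolute constant $J_{0}$ with the following property. Let $N\in[1,2]$, $J\geq J_{0}$ and $L\geq 5$. In the $\vert\phi\vert^{4}$ model, assume also that $J\geq 7/g$.
\begin{enumerate}
\item With probability at least $1/4$, one of the loops is non-contractible.
\item In the homogeneous models, for every integer $1\leq r<L/2$,
\begin{displaymath}
\sum_{\vert x\vert_{\infty}=r}\E[\sigma_{0}\sigma_{x}]\geq\dfrac{1}{32J(r+1)}.
\end{displaymath}
In particular, the susceptibility $\sum_{x}\E[\sigma_{0}\sigma_{x}]$ tends to infinity with $L$.
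\item In the homogeneous models, for every $h\in[2/L,1)$,
\begin{displaymath}
p_{L}(h)=p_{L}(-h)\geq\dfrac{h^{2}\log(1/h)}{96J}.
\end{displaymath}
In particular, no limit of $p_{L}$ as $L\to+\infty$ is twice differentiable at $0$.
\end{enumerate}
\end{thm}

\begin{rmk}
There is also a phase with small loops, so that this is indeed a transition. In the spin $O(N)$ model with $J<\frac{1}{2}\log 2$, Lemma \ref{Lem FK} bounds $\omega$ by a subcritical percolation. Then $\E[\sigma_{0}\sigma_{x}]$ decays exponentially. As each loop is red with probability at least $1/2$, the probability of a non-contractible loop decays exponentially in $L$. The $\vert\phi\vert^{4}$ model, written in terms of $\ell$, makes sense for every real $J$. For $J<-1/g$ it is a soup with positive killing, weighted by the decreasing function $\prod_{x}e^{-4g\ell_{x}^{2}}$. By the Harris inequality for Poisson point processes, non-contractible loops are again exponentially unlikely.
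\end{rmk}

Here is how the proof goes. By Lemma \ref{Lem majority} and planarity, $H$ has long crossings. We will see that outside $H$ the amplitude $u_{x}$ is still typically at least of order $J^{-1/2}$. An edge that touches $H$ thus has a red coupling at least of order $J^{1/2}$, and is closed only with a small probability. An edge that does not touch $H$ has a red coupling at least of order $1$, and is open with a probability bounded below. The edges of the first kind that are closed can cut a crossing of $H$, and those of the second kind that are open can create one. We will show that the net effect is at least as good as adding and removing vertices of $H$ independently, at equal rates. This operation preserves the conclusion of Lemma \ref{Lem majority}.

\subsection{Estimates at one vertex}

In this section $J\geq 2$. By Lemma \ref{Lem links}, for $M\in[0,1]$,
\begin{equation}
\label{Eq derivative}
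0\leq f_{x}\dfrac{\partial}{\partial f_{x}}\log Z_{M}(J[f])\leq 8+3Jf_{x}\sum_{y\sim x}f_{y},
\end{equation}
since the middle term is the mean number of links on the four edges at $x$. A vertex $x$ will be called \textit{regular} if $\rho_{x}\in[1/2,2]$. For the conditioned soup all vertices are regular, and the next lemma is not needed.

\begin{lemma}
\label{Lem regular}
Consider the $\vert\phi\vert^{4}$ model with $gJ\geq 7$. Given $\xi$, the set of irregular vertices is dominated by an independent site percolation whose parameter depends only on $J$ and tends to $0$ as $J\to+\infty$.
\end{lemma}

\begin{proof}
Set $\Lambda:=gJ^{2}\geq 7J$. By Lemma \ref{Lem color} and \eqref{Eq phi4}, the density of $\rho$ given $\xi$ is proportional to $e^{F(\rho)}\prod_{x}e^{-\Lambda(\rho_{x}^{2}-1)^{2}}$, where
\begin{displaymath}
e^{F(\rho)}=Z_{1}(J[u])Z_{N-1}(J[v])\prod_{x\in V}\rho_{x}^{N-1}.
\end{displaymath}
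From \eqref{Eq derivative} and $u_{x}u_{y}+v_{x}v_{y}\leq\rho_{x}\rho_{y}$ we get
\begin{equation}
\label{Eq dF}
0\leq\dfrac{\partial F}{\partial\rho_{x}}\leq\dfrac{17}{\rho_{x}}+3J\sum_{y\sim x}\rho_{y}.
\end{equation}
Fix $x$, and condition further on which of the other vertices are regular. It suffices to bound the probability that $x$ is irregular under this conditional law.

As $F$ is non-decreasing in $\rho_{x}$, the variable $\rho_{x}$ dominates the law on $\R_{+}$ with density proportional to $e^{-\Lambda(t^{2}-1)^{2}}$. So the probability of $\rho_{x}<1/2$ tends to $0$ as $J\to+\infty$, uniformly in $\Lambda\geq 7J$.

For large values, let $f_{y}:=(\rho_{y}-2)_{+}$. If $y$ is conditioned to be regular, then $f_{y}=0$. Otherwise we integrate by parts in $\rho_{y}$ on $(2,+\infty)$. On this interval $4\Lambda\rho_{y}(\rho_{y}^{2}-1)\geq 12\Lambda(2+f_{y})$, while $\partial F/\partial\rho_{y}\leq 9+24J+3J\sum_{z\sim y}f_{z}$. Thus
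\begin{displaymath}
1\geq\PP(\rho_{y}>2)
=\E\Big[f_{y}\Big(4\Lambda\rho_{y}(\rho_{y}^{2}-1)-\dfrac{\partial F}{\partial\rho_{y}}\Big)\Big]
\geq 12\Lambda\E[f_{y}^{2}]-3J\sum_{z\sim y}\E[f_{y}f_{z}].
\end{displaymath}
Taking $y$ that maximizes $\E[f_{y}^{2}]$, we obtain $\max_{y}\E[f_{y}^{2}]\leq 1/(12J)$. So with probability at least $1-1/(3J)$, the four neighbors $y$ of $x$ have $\rho_{y}\leq 3$. In that case, by \eqref{Eq dF}, the density of $\rho_{x}$ given all the other values has logarithmic derivative at most $12+36J-\frac{15}{2}\Lambda\leq-J$ on $[3/2,+\infty)$. Then $\rho_{x}>2$ has probability at most $e^{-J/2}$.
\end{proof}

Let $\nu$ be the probability measure on $(0,1)$ with density proportional to $e^{-56t^{2}}$.

\begin{lemma}
\label{Lem noise}
Condition on $\rho$, on $H$ and on $(\xi_{y})_{y\neq x}$. If $x$ and its neighbors are regular, then the law of $\sqrt{J\xi_{x}}$ dominates $\nu$.
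\end{lemma}

\begin{proof}
If $x\in H$, then $\sqrt{J\xi_{x}}\geq 1$. Otherwise $N>1$, and by Lemma \ref{Lem color} the variable $r=\sqrt{\xi_{x}}$ has a density on $(0,2^{-1/2})$ proportional to
\begin{displaymath}
(1-r^{2})^{\frac{N-3}{2}}\,Z_{1}(J[u])\,Z_{N-1}(J[v]).
\end{displaymath}
The first two factors are non-decreasing in $r$. For the third one, \eqref{Eq derivative} gives
\begin{displaymath}
\dfrac{\partial}{\partial r}\log Z_{N-1}(J[v])\geq-\dfrac{r}{1-r^{2}}(8+48J)\geq-112Jr.
\end{displaymath}
So the density is $e^{-56Jr^{2}}$ times a non-decreasing function. Therefore $\sqrt{J}r$ dominates the law on $(0,\sqrt{J/2})$ with density proportional to $e^{-56t^{2}}$, and this law dominates $\nu$.
\end{proof}

\subsection{Compensation of the defects}

Let $\calN(x)$ be the set of the $13$ vertices at graph distance at most $2$ from $x$. Consider three \textit{types} of vertices, ordered as bad $<$ neutral $<$ strong. The next lemma is a domination statement in the spirit of \cite{LSS}. The important point is that the marks $+$ and $-$ have the same probability.

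\begin{lemma}
\label{Lem marks}
For every $p\in(0,1)$ there are $\varepsilon>0$ and $q\in(0,1/2)$ such that the following holds. Let the vertices have i.i.d. types, with $\PP(\text{bad})\leq\varepsilon$ and $\PP(\text{strong})\geq p$. Then the types can be coupled with i.i.d. marks in $\{+,-,0\}$, of probabilities $q$, $q$ and $1-2q$, so that for every $x$:
\begin{enumerate}
\item if the mark of $x$ is not $-$, then no vertex of $\calN(x)$ is bad;
\item if the mark of $x$ is $+$, then every vertex of $\calN(x)$ is strong.
\end{enumerate}
\end{lemma}

\begin{proof}
Define successively $a$, $q$, $b$ and $\varepsilon$ by
\begin{displaymath}
1-(1-a)^{13}=p,\qquad q=(1-q)a^{13},\qquad 1-(1-b)^{13}=q,\qquad\varepsilon=b^{13}.
\end{displaymath}
To the ordered pairs $(x,y)$ with $y\in\calN(x)$, attach independent Bernoulli variables $A_{xy}$ and $B_{xy}$, of parameters $a$ and $b$. Give $x$ the mark $-$ if $B_{xy}=1$ for some $y$. Otherwise, give it the mark $+$ if $A_{xy}=1$ for all $y$, and the mark $0$ if not. Declare $y$ bad if $B_{xy}=1$ for all $x$. Otherwise, declare it strong if $A_{xy}=1$ for some $x$, and neutral if not.

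The marks are read from different rows of the arrays, so they are i.i.d., and they have the required law. The types are read from different columns, so they are i.i.d. too, with $\PP(\text{bad})=\varepsilon$ and $\PP(\text{strong})\leq p$. The properties (1) and (2) hold by construction, and they persist if the types are increased. Finally, the types in the statement dominate those just constructed.
\end{proof}

\begin{prop}
\label{Prop S}
There are absolute constants $J_{0}$ and $q\in(0,1/2)$ such that under the assumptions of Theorem \ref{Thm main}, the model can be coupled with i.i.d. marks in $\{+,-,0\}$, of probabilities $q$, $q$ and $1-2q$, and independent of $H$, so that the set
\begin{equation}
\label{Eq S}
S:=\big(H\cup\{x\text{ with mark }+\}\big)\setminus\{x\text{ with mark }-\}
\end{equation}
has the following properties.
\begin{enumerate}
\item For every $x\in S$, the four edges at $x$ are open and $u_{x}\geq 1/(4\sqrt{J})$.
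\item $S$ stochastically dominates $V\setminus S$.
\end{enumerate}
\end{prop}

\begin{proof}
We sample the model in stages, starting with $H$.
\begin{itemize}
\item Given $H$, we sample $\rho$ together with an independent site percolation $I$ that contains the irregular vertices. This is possible by Lemma \ref{Lem regular}. For the conditioned soup, $I=\emptyset$.
\item Next we sample $\xi$ from its law given $(H,\rho)$, one vertex after the other. By Lemma \ref{Lem noise}, we can do so together with i.i.d. variables $t_{x}$ of law $\nu$, such that $\sqrt{J\xi_{x}}\geq t_{x}$ whenever $x$ and its neighbors are regular.
\item Then we sample $\omega$ from its law given $(\rho,\xi)$. By Lemma \ref{Lem FK}, we can do so together with i.i.d. uniform variables $U_{e}$ on $(0,1)$, such that $e=\{x,y\}$ is open whenever $U_{e}\leq\tanh(Ju_{x}u_{y})$.
\end{itemize}
The colored wiring is sampled last, from its law given $(\rho,\xi,\omega)$. At each stage, the conditional law of the new auxiliary family does not depend on the previous stages. So $H$, $I$, $t$ and $U$ are independent.

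Let each vertex own the edge to its right and the edge above it. Call $x$ bad if $x\in I$, or $t_{x}<J^{-1/4}$, or $U_{e}>\tanh(J^{1/4}/6)$ for an edge $e$ owned by $x$. Call $x$ strong if it is not bad, $t_{x}\geq 1/2$, and $U_{e}\leq\tanh(1/16)$ for both edges owned by $x$. These types are i.i.d. and independent of $H$. As $J\to+\infty$, uniformly in all the other parameters,
\begin{displaymath}
\PP(\text{bad})\to 0,\qquad\PP(\text{strong})\to 2p:=\nu([1/2,1))\tanh(1/16)^{2}>0.
\end{displaymath}
So there is an absolute constant $J_{0}\geq 2$ such that Lemma \ref{Lem marks} applies with this $p$ for $J\geq J_{0}$. We sample the marks from their conditional law given the types. They are independent of $H$.

Let $x\in S$ and $y\sim x$. No vertex of $\calN(x)$ is bad. In particular $x$, $y$ and their neighbors are regular, whence $\sqrt{J}u_{x}\geq t_{x}/2$ and $\sqrt{J}u_{y}\geq t_{y}/2$. If $x\in H$, then $u_{x}\geq 1/3$, and
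\begin{displaymath}
Ju_{x}u_{y}\geq\dfrac{\sqrt{J}}{3}\cdot\dfrac{J^{-1/4}}{2}=\dfrac{J^{1/4}}{6}.
\end{displaymath}
The edge $\{x,y\}$ is then open, because its owner is not bad. If $x\notin H$, then $x$ has the mark $+$, so $x$ and $y$ are strong. Then $\sqrt{J}u_{x}$ and $\sqrt{J}u_{y}$ are at least $1/4$, and $\{x,y\}$ is open because its owner is strong. This proves (1).

For (2), observe that $V\setminus S$ is obtained from $V\setminus H$ by the rule \eqref{Eq S} with $+$ and $-$ exchanged. This exchange preserves the law of the marks, the marks are independent of $H$, and the rule is increasing in $H$. So (2) follows from Lemma \ref{Lem majority}.
\end{proof}

Two vertices will be called $*$-\textit{neighbors} if they are corners of the same face. Two $*$-neighbors are adjacent or have a common neighbor. Thus, by Proposition \ref{Prop S} (1), any $*$-path in $S$ can be turned into an open path, by replacing each diagonal step with two sides of the corresponding face.

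\begin{proof}[Proof of Theorem \ref{Thm main}]
(1) One of the sets $S$ and $V\setminus S$ contains a $*$-cycle with a non-zero homology class modulo $2$. To see this, triangulate the torus by adding a diagonal to each face. The two sets span two subcomplexes, which have open neighborhoods that retract by deformation onto them and cover the torus. If neither contained such a cycle, all the degree one cohomology classes modulo $2$ would vanish on both neighborhoods. Then all their cup products would vanish, which is not the case on the torus.

By Proposition \ref{Prop S} (2), the set $S$ contains such a cycle with probability at least $1/2$, and then so does $\omega$. Given such an $\omega$, by Lemma \ref{Lem FK} (2), the homology class of $\eta$ is uniform in a non-trivial group. So it is non-zero with probability at least $1/2$. This class is the sum of the classes of the red loops, and when it is non-zero one of these loops is non-contractible.

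(2) In the square $\{0,\dots,r\}^{2}$, either $S$ contains a $*$-path from left to right, or $V\setminus S$ contains a path from top to bottom. In the homogeneous models, the law of $S$ is invariant under the symmetries of the torus. With Proposition \ref{Prop S} (2) we get
\begin{equation}
\label{Eq crossing}
\PP\big(S\text{ contains a left-right $*$-crossing of }\{0,\dots,r\}^{2}\big)\geq\dfrac{1}{2}.
\end{equation}
The endpoints $x,y$ of such a crossing are connected in $\omega$, and $u_{x}u_{y}\geq 1/(16J)$. By \eqref{Eq two point},
\begin{displaymath}
\sum_{i,j=0}^{r}\E[\sigma_{(0,i)}\sigma_{(r,j)}]\geq\dfrac{1}{32J}.
\end{displaymath}
Each displacement $(r,j-i)$ occurs at most $r+1$ times in this sum, and all correlations are non-negative. This gives (2).

(3) For a cluster $\mathcal C$ of $\omega$, write $u(\mathcal C):=\sum_{x\in\mathcal C}u_{x}$, and let $\mathcal C_{0}$ be the cluster of $0$. We average over the signs, and apply Jensen's inequality and the bound $\log\cosh t\geq\frac{1}{3}\min(t^{2},t)$ for $t\geq 0$. By translation invariance,
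\begin{displaymath}
p_{L}(h)\geq\dfrac{1}{L^{2}}\E\Big[\sum_{\mathcal C}\log\cosh(hu(\mathcal C))\Big]
\geq\dfrac{h^{2}}{3}\E\big[u_{0}\min(u(\mathcal C_{0}),1/h)\big].
\end{displaymath}
Let $Y$ be the size of the $*$-connected component of $0$ in $S$, with $Y=0$ if $0\notin S$. By Proposition \ref{Prop S} (1),
\begin{displaymath}
u_{0}\min(u(\mathcal C_{0}),1/h)\geq\dfrac{\min(Y,1/h)}{16J}.
\end{displaymath}
By \eqref{Eq crossing} with $r=j-1\geq 0$ and a union bound over the left side, $\PP(Y\geq j)\geq 1/(2j)$ for $1\leq j\leq L/2$. Hence $\E[\min(Y,1/h)]\geq\frac{1}{2}\log(1/h)$, and (3) follows.
\end{proof}

\section{The infinite volume limit and further questions}
\label{Sec plane}

\subsection{Loops around every face}

Consider a homogeneous model under the assumptions of Theorem \ref{Thm main}. By Lemmas \ref{Lem links} and \ref{Lem color}, the mean number of links on $\{x,y\}$ is at most $4+3J\E[\rho_{x}\rho_{y}]$. This is bounded uniformly in $L$, by the moment bound in the proof of Lemma \ref{Lem regular}. So the wirings converge locally in law along subsequences as $L\to+\infty$. A limit is a translation invariant wiring of $\Z^{2}$, made of finite loops and possibly of infinite paths. We say that a loop \textit{surrounds} a face if its winding number around it is odd.

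\begin{thm}
\label{Thm plane}
In any such limit, almost surely there is an infinite path or every face is surrounded by infinitely many loops.
\end{thm}

We will use two results on site percolation on $\Z^{2}$. The first is \cite[Theorem~1]{GHZ}: a random set that is tail trivial, positively associated and stochastically dominated by its complement has a.s. zero or a.s. infinitely many infinite components. The second is the theorem of Burton and Keane \cite{BK}: a translation invariant random set with finite energy has a.s. at most one infinite component. The first one will be applied given the loops, as in \cite{GHZ}. The second step of the proof below is a version of the XOR trick of \cite{CGHP}.

\begin{proof}
Passing to a further subsequence, we may assume that the colored wiring, $H$, $\omega$ and the marks converge jointly. In the limit, the marks are i.i.d. and independent of $H$, and the edges at the vertices of $S$ are open. The joint law of the colored wiring and $H$ is translation invariant. Let $\mathcal F$ be the event that the uncolored wiring $w$ has no infinite path. We may assume that $\PP(\mathcal F)>0$.

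\smallskip

\textit{Step 1: a.s. on $\mathcal F$, every finite set is enclosed by a $*$-circuit in $S$.} Let $S'$ be defined by \eqref{Eq S} with new marks, independent of everything else. Condition on $w\in\mathcal F$. The colors of the loops are i.i.d. Given the colors, the events $\{x\in H\}$ are independent, and the probability of each is a non-decreasing function of the number of red link ends at $x$. These properties are inherited from the tori, since all the loops are finite.

Thus, given $w$, the set $S'$ is an increasing function of independent variables, each of which affects finitely many vertices. By the Harris inequality and Kolmogorov's $0$-$1$ law, $\Z^{2}\setminus S'$ is positively associated and tail trivial. It is dominated by $S'$, by the proofs of Lemma \ref{Lem majority} and Proposition \ref{Prop S} (2). So it has zero or infinitely many infinite components. On the other hand, the law of $S'$ given $\mathcal F$ is translation invariant, and it has finite energy because of the marks. Therefore, a.s. on $\mathcal F$, the set $\Z^{2}\setminus S'$ has no infinite component, and every finite set is enclosed by a $*$-circuit in $S'$.

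It follows that a.s. on $\mathcal F$, the conditional probability of this last event given $H$ equals $1$. As $S$ and $S'$ have the same law given $H$, Step 1 is proved.

\smallskip

\textit{Step 2.} Fix a face $f$ incident to the origin. Let $\mathcal E\subseteq\mathcal F$ be the event that there is no infinite path and only finitely many loops surround $f$. A loop that surrounds exactly one of two given faces must cross a fixed dual path between them, and only finitely many loops do so. Hence $\mathcal E$ does not depend on $f$, and it is translation invariant. We have to show that $\PP(\mathcal E)=0$. Set
\begin{displaymath}
\Psi:=\1_{\mathcal E}\,(-1)^{\#\{\text{red loops surrounding }f\}}.
\end{displaymath}
Given $\delta>0$, there are $m$ and a function $\Phi$ with values in $[-1,1]$, depending only on the colored links and the matchings at the vertices of $B_{m}:=[-m,m]^{2}$, such that $\E[\vert\Psi-\Phi\vert]\leq\delta$.

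Let $R>m$ and $z=(3R,0)$. Denote by $\Psi_{z}$ and $\Phi_{z}$ the translates of $\Psi$ and $\Phi$ by $z$. Fix a dual path from $f$ to $f+z$. Let $\chi$ be $1$ or $-1$ according to whether this path crosses $\eta$ an even or an odd number of times. Then
\begin{equation}
\label{Eq parity}
\Psi\Psi_{z}\chi=\1_{\mathcal E}.
\end{equation}
Let $\mathcal A_{R}$ be the event that $\omega$ contains an even subgraph $\Gamma$, with vertices in $B_{R}\setminus B_{m}$, that the dual path crosses an odd number of times. By Step 1, $\PP(\mathcal E\setminus\mathcal A_{R})\to 0$ as $R\to+\infty$.

On a large torus, condition on $\rho$, $\xi$, the blue wiring and $\omega\in\mathcal A_{R}$, and choose such a $\Gamma$. By Lemma \ref{Lem FK} (2), replacing $\eta$ with its symmetric difference with $\Gamma$ preserves the law of $\eta$. It changes the sign of $\chi$. It does not change $\eta$ on the edges that touch $B_{m}$ or $B_{m}+z$. So by Lemmas \ref{Lem color} and \ref{Lem FK} (3), it does not change the conditional expectation of $\Phi\Phi_{z}$ given $\eta$. Consequently,
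\begin{displaymath}
\E\big[\Phi\Phi_{z}\chi\1_{\mathcal A_{R}}\big]=0.
\end{displaymath}
The integrand is local and bounded, so the identity holds in the limit too. Comparing with \eqref{Eq parity}, we get $\PP(\mathcal E\cap\mathcal A_{R})\leq 2\delta$. We conclude by letting $R\to+\infty$ and then $\delta\to 0$.
\end{proof}

\subsection{Further questions}

Our proof needs a color of weight exactly $1$. So it does not reach the intensities $\alpha<1/2$, which correspond to $\beta\in(-1,0)$ in \cite{LupuDyson}. A weak statement does follow for them. Take a color of weight $N<1$ inside the model with loop weight $1$. By Lemma \ref{Lem color} and Theorem \ref{Thm main}, on every torus there is a field $\rho$ with values in $(0,1]$ such that under $\PP_{N,J_{0}[\rho]}$, a non-contractible loop occurs with probability at least $N/4$. Thus, for no $N\in(0,2]$ can the loops be exponentially small uniformly over bounded occupation fields.

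\begin{quest}
Does Theorem \ref{Thm main} (1) hold for $0<N<1$ and $\rho\equiv 1$?
\end{quest}

For $1<N<2$, the low temperature phase is expected to be a Goldstone phase \cite{JRS}, where correlations decay only as a power of the logarithm of the distance. The bound in Theorem \ref{Thm main} (2) is much weaker than that. Also, we know of no monotonicity in $J$ for non-integer $N$.

\begin{quest}
Let $1<N<2$. For large $J$, does $\E[\sigma_{0}\sigma_{x}]$ tend to $0$ in infinite volume, and more slowly than any power of $\vert x\vert$? Is there a single critical value of $J$?
\end{quest}

\end{document}
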